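\documentclass[11pt]{article} \textwidth=6in \oddsidemargin=0in
\usepackage{amsmath,amssymb}
\begin{document}
\def\be{\begin{equation}} \def\ee{\end{equation}}
\def\bc{\begin{center}} \def\ec{\end{center}}
\def\noi{\noindent} \def\qed{\hfill$\Box$} \def\sp{\vspace{1ex}}
\def\inv{^{-1}} \def\ph{\varphi} \def\th{\theta} \def\la{\lambda}
\def\ep{\varepsilon} \def\xb{\bar\xi} \def\eb{\bar\eta}
\def\Re{{\rm Re}\,} \def\Im{{\rm Im}\,}
\def\HH{\mathcal H} \def\VV{\mathcal V} \def\KK{\mathcal K} \def\CC{\mathcal C}

\hfill Claude. Autonomous unpublished manuscript

\bc{\large\bf Natural Boundary for the Free Energy of the Ising Model\\
with Next-Nearest-Neighbor Interactions}\ec

\begin{abstract}
Tracy and Widom proved that certain sums of Toeplitz determinants, modelled on the Ising susceptibility, have natural boundaries. They asked whether this is also a phenomenon of statistical mechanics. We find a natural boundary in the bulk free energy of a model with no known exact solution, the anisotropic square-lattice Ising model with a weak next-nearest-neighbor coupling. For almost every small value of that coupling the free energy has arcs of singularities, both in a nearest-neighbor coupling and in the temperature. We then extend the result to almost every small perturbation in a wide class of even finite-range interactions.
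\end{abstract}

\bc{\bf I. Introduction}\ec

Onsager's free energy of the two-dimensional Ising model has only isolated singularities when it is continued to complex temperature. Guttmann and Enting \cite{ge} observed that in the anisotropic series for the susceptibility, and for several unsolved models, singularities appear to become dense on a curve. They proposed this as a mark of unsolvability. Nickel \cite{nickel} located such singularities in the particle expansion of the susceptibility and conjectured a natural boundary. The anisotropic case is discussed in \cite{ongp}.

Tracy and Widom proved the corresponding conjecture for the diagonal susceptibility \cite{tw1}, and then for a class of sums of Toeplitz determinants \cite{tw3}. In the latter paper they asked whether natural boundaries are a phenomenon of statistical mechanics, of Toeplitz determinants, or of both. Their theorem settles the second part. Here we address the first, in a model for which no determinant formula is known.

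Give spins $\sigma_{t,j}=\pm1$ on $\mathbb Z^2$ the Boltzmann weight
\[\exp\sum_{t,j}\big[K_1\,\sigma_{t,j}\sigma_{t,j+1}+K_2\,\sigma_{t,j}\sigma_{t+1,j}
+K_3\,(\sigma_{t,j}\sigma_{t+1,j+1}+\sigma_{t,j+1}\sigma_{t+1,j})\big].\]
By the {\it free energy} $f$ we mean the limit of $\log Z$ per site, less $K_1+K_2+2K_3$. Set
\[x=e^{-2K_1},\qquad y=e^{-2K_2},\qquad w=e^{-2K_3}.\]
When $K_3=0$ and $K_2>0$, the series for $f$ in $x$ has radius of convergence $x_c=\tanh K_2$, and $f$ continues across the circle of convergence except at $\pm x_c$. We call a boundary arc a {\it natural boundary} if $f$ cannot be continued across any of its points.
\sp

\noi{\bf Theorem 1}. Let $K_2>0$ lie outside a certain countable set, and let $\delta>0$ be small. For all sufficiently small $K_3$ outside a set of logarithmic capacity zero, $f$ continues analytically from $x=0$ up to two rectifiable arcs within Hausdorff distance $\delta$ of
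\[\{x_c\,e^{\pm i\ph}:\ \delta\le\ph\le\pi-\delta\},\]
and these arcs are a natural boundary.
\sp

\noi{\bf Theorem 2}. Let $K_i=\beta J_i$, where $J_1,J_2>0$ and $J_1/J_2$ lies outside a certain countable set. Let $\beta_c$ be the critical point for $J_3=0$. For all sufficiently small $J_3$ outside a set of capacity zero, the continuation of $f$ in $\beta$ from low temperature has a natural boundary along an arc near $\beta_c+i\pi/J_2$.
\sp

A set of capacity zero meets the real line in measure zero, so the theorems apply to almost every weak real coupling. In Section IV they are extended to more general interactions. They say nothing about the small gaps at the critical points $\pm x_c$, and Theorem 2 does not cover $J_1=J_2$.

Differential transcendence has recently been obtained for the Ising model in a field \cite{lt} and in three dimensions \cite{llqs}. That property does not imply a natural boundary, as the gamma function shows.

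The free energy is that of a system of weakly interacting fermions. We first continue it up to the curve on which these fermions become massless. For this we use the renormalization group, which was applied to perturbed Ising models at real temperature in \cite{ggm} and to fermions with quadratic dispersion in \cite{bm}. Next we show that at a root of unity of order $\ell$ the coefficient of $K_3^{2\ell-4}$ has a singularity of Nickel's type. The analysis is a relative of that in \cite{tw2}. It comes down to showing that $\ell$ particles can be created at tree level, a familiar test for nonintegrability \cite{dorey}. Finally, an argument of Hartogs type in the two variables $x$ and $K_3$ shows that the higher orders cannot cancel the singularity.

Section II sets up the fermionic expansion and states three propositions. Theorem 1 is proved in Section III, and the extensions are in Section IV. The propositions are proved in two appendices.

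\bc{\bf II. Preliminaries}\ec

In terms of Peierls contours the model is a vertex model on the dual lattice \cite{fw}. An empty vertex has weight 1. A vertical line, a horizontal line, a corner and a crossing have the respective weights
\[u=xw^2,\qquad v=yw^2,\qquad c=(xy)^{1/2}w,\qquad d=xy.\]
As in \cite{samuel}, attach Grassmann variables $\xi,\eta,\xb,\eb$ to the half-edges pointing down, left, up and right from each vertex $z=(t,j)$. When a staircase is swept across a rectangle, each vertex acts on two adjacent edges by a parity-preserving operator with kernel
\[1+u\,\xb\xi+v\,\eb\eta+c\,(\xb\eta+\eb\xi+\xb\eb+\xi\eta)+d\,\xb\eb\xi\eta.\]
Its logarithm is its quadratic part plus $g\,\xb\eb\xi\eta$, where
\be g=d+uv-2c^2=xy\,(1-w^2)^2.\label{g}\ee
Composing the kernels expresses the normalized partition function, with plus boundary conditions, as $\int e^{S+V}$. Here
\be S=\sum_z\big[-\xb(X-u)\xi-\eb(Y-v)\eta+c\,\xb(\eta+\eb)+c\,\xi(\eta-\eb)\big],
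\qquad V=g\sum_z\xb\eb\xi\eta,\label{S}\ee
and $X,Y$ are the unit shifts in $t,j$.

We write $\Psi=(\xi,\xb,\eta,\eb)$ and $S=\frac12\Psi^TM\Psi$. In Fourier variables $k=(E,\th)$ we have $X=e^{iE}$ and $Y=e^{i\th}$. The covariance is $G(k)=-M(k)\inv=-G(-k)^T$, and
\begin{align*}P=\det M={}&(X-u)(X\inv-u)(Y-v)(Y\inv-v)\\
&-c^2(X+X\inv-2u)(Y+Y\inv-2v)+4c^4.\end{align*}
The null vectors of $M(k)$ are the solutions of
\be\begin{array}{ll}(X-u)\xi=c(\eta+\eb),&\quad(X\inv-u)\xb=-c(\eta-\eb),\\[.5ex]
(Y-v)\eta=c(\xi-\xb),&\quad(Y\inv-v)\eb=c(\xi+\xb).\end{array}\label{null}\ee
Both $S$ and $V$ are invariant under the reflection
\be j\to-j,\qquad(\xi,\xb,\eta,\eb)\to(i\xi,-i\xb,i\eb,i\eta).\label{refl}\ee

For $R\ge1$ let $|z|_R=|t|/R^2+|j|/R$. For a function $m$ on the torus let $\|m\|_R$ be the $\ell^1$ norm of its Fourier coefficients with weight $(1+|z|_R)^2$. This is a Banach algebra norm. For matrices we sum over the entries, and $\int$ denotes the mean over the torus.

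An {\it interaction} is a translation-invariant even series $V=\sum_{n\ge2}V_n$, with $V_n$ of degree $n$ in the field. Let $\|V_n\|_R$ be the $\ell^1$ norm, modulo translations, of its antisymmetric kernel, with weight $(1+{\rm diam}_R\{z_1,\dots,z_n\})^2$. Put $\|V\|_{R,\kappa}=\sum\kappa^n\|V_n\|_R$. For a Gaussian field $\Psi'$ with covariance $C$, expand $\log\langle e^{V(\Psi+\Psi')}\rangle$ in cumulants. We denote the constant term per site by $\Phi(C,V)$ and the rest by $W(\Psi)$. The following estimate is of a standard kind.
\sp

\noi{\bf Proposition 1}. If $\int|C|\le\kappa^2$ and $\|C\|_R\,\|V\|_{R,8\kappa}\le\kappa^2/2$, then the expansions converge, depend holomorphically on $C$ and $V$, and satisfy $|\Phi|+\|W\|_{R,\kappa}\le2\|V\|_{R,8\kappa}$.
\sp

We use two rules of Gaussian integration:
\be\Phi(C+C',V)=\Phi(C,V)+\Phi(C',W),\label{add}\ee
\be\Phi(C',W)={\textstyle\frac12}\int\log(1+C'\Sigma)+\Phi\Big(\frac{C'}{1+C'\Sigma},\,W-W_2\Big).\label{abs}\ee
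The second is for a one-component field, and $\Sigma$ is a fixed multiple of the Fourier transform of the kernel of $W_2$. For summable covariances both hold order by order in $V$.\footnote{When $V$ has bounded degree, each order is a finite sum of absolutely convergent Feynman graphs. The general case follows by continuity.} Hence they hold whenever both sides stay holomorphic as $V$ is multiplied by a parameter in the closed unit disc.

If $\max(|u|,|v|)+2|c|<1$ then in every rectangle $M$ is inverted by a uniformly convergent Neumann series. The bounds in the proof of Proposition 1 then hold uniformly in the rectangle, and for small $g$ the termwise limit gives
\be f={\textstyle\frac12}\int\log P+\Phi(G,V).\label{f}\ee
The right side is even in $c$. It continues $f$ along any compact path on which $P$ has no zeros on the torus, provided $g$ is small enough. Also $f$ is even in $x$, since closed contours have an even number of vertical edges.

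When $K_3=0$ we have $c^2=uv$. With $\hat a=(a+a\inv)/2$ and $\hat b=(b+b\inv)/2$,
\be P=2u(1-v^2)\Big[\hat a\cos^2\frac\th2+\hat b\sin^2\frac\th2-\cos E\Big],\qquad
a=u\,\frac{1+v}{1-v},\quad b=u\,\frac{1-v}{1+v}.\label{P}\ee
For $0<y<1$ and $0<|x|<x_c$ the numbers $a,b$ lie on one radius of the open unit disc. So the segment $[\hat a,\hat b]$ misses $[-1,1]$, and $P$ has no zeros on the torus. The same is true at $x=0$.

From now on $I\subset(0,\pi)$ is a compact interval, $s$ is near $iI$, $\la$ is small, and
\[x=e^{-s}\,\frac{1-y}{1+y},\qquad K_3=\la\,\tau.\]
For Theorem 1, $y$ is constant and $\tau=1$. With Theorem 2 in mind we allow $y$ and $\tau\ne0$ to be holomorphic functions of $s$. We assume that
\be y\in\VV=\{|v|<1\}\setminus(-1,0]\quad{\rm and}\quad\Im\hat b>0\qquad{\rm when}\ \la=0,\ s\in iI.\label{hyp}\ee
This holds if $0<y<1$.

At $s=i\ph$, $\la=0$ the only zeros of $P$ on the torus are $\pm k_0$, where $k_0=(\ph,0)$. For nearby parameters $P$ is, near $k_0$, a nonvanishing multiple of
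\[Q(k)=\gamma(\th)-iE,\qquad\gamma(\th)=\mu+D\th^2+O(\th^4).\]
Here $\gamma$ is holomorphic and even. At $\la=0$ we have $\mu=s$ and $D=(\hat b-\hat a)/(4\sinh s)$, so $\Re D>0$ by (\ref{hyp}). {\it We use $(\mu,\la)$ as coordinates in place of $(s,\la)$.} When $\Re\mu>0$ there are no zeros of $P$ on the torus.

The zero of $P$ is simple, so the polar part of $G$ has the form $r(\th)\,r'(\th)^T/Q$. The vectors $r$ and $r'$ are null vectors of $M$ at $\pm(-i\gamma(\th),\th)$. By (\ref{null}) we may normalize the $\xb$-component of $r$ to be 1.

Fix a smooth even $\chi$, equal to 1 on $[-1,1]$ and supported in $(-2,2)$. For large $R$ put
\[\chi_R(k)=\chi(R^2(E-\ph))\,\chi(R\th),\qquad\varrho(k)=r(\th)\,\chi_{R/2}(k)+r'(-\th)\,\chi_{R/2}(-k).\]
Writing $[m](k)=m(k)-m(-k)$, we have
\be G(k)=G_R(k)+\varrho(k)\;[\chi_R/Q](k)\;\varrho(-k)^T.\label{split}\ee
The function $G_R$ is smooth on the torus. It is holomorphic in the parameters when $R^2|\mu-i\ph|$ and $\la$ are small.

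Let $\Theta_R$ be the Fourier multiplier $\chi_{R/2}(k)+\chi_{R/2}(-k)$.
\sp

\noi{\bf Proposition 2}. There is a constant $C_0\ge1$ such that for $R'\ge R$:

(a) if $m$ is even in $\th$, then $\|\chi_{R'/2}\,(m-m(k_0))\|_{R'}\le C_0\,(R/R')^2\,\|m\|_R$;

(b) if $\psi$ has one component and $n\ge4$, then $\|V_n(\Theta_{R'}\psi)\|_{R'}\le C_0^n\,(R/R')^2\,\|V_n\|_R$.
\sp

Finally, let $e^{i\ph}$ be a root of unity of even order $\ell\ge6$. For momenta with $k_1+\dots+k_\ell=0$ modulo $2\pi$, define the {\it tree amplitude} $A(k)[r_1,\dots,r_\ell]$ as the sum of the Feynman trees with four-valent vertices and $\ell$ labelled legs. Leg $i$ carries $k_i$ and $r_i\in\mathbb C^4$. Each vertex contributes a $4\times4$ determinant, and each internal line contributes $G$ at the momentum flowing through it.

Take $K_3=0$, $v\in\VV$, and small $\th=(\th_1,\dots,\th_\ell)$ with $\sum\th_i=0$. The equation $\sum\gamma(\th_i)=i\ell\ph$ determines $s=i\ph+O(|\th|^2)$. With this $s$ and $k_i=(-i\gamma(\th_i),\th_i)$, define
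\be\HH(\th,v)=A(k)[r(\th_1),\dots,r(\th_\ell)]\cdot A(-k)[r'(\th_1),\dots,r'(\th_\ell)].\label{H}\ee
Internal lines have momenta near $nk_0$ with $n$ odd and $3\le n\le\ell-3$, where $P\ne0$ by (\ref{P}). So $\HH$ is holomorphic near $\{0\}\times\VV$.
\sp

\noi{\bf Proposition 3}. The function $\HH$ is not identically zero. Let $H^*(\th,v)$ be the first term of its homogeneous expansion in $\th$ that is not identically zero. Then the integral of $H^*$ over the unit sphere of the real hyperplane $\sum\th_i=0$ vanishes only for $v$ in a countable set $Z_\ph$.

\bc{\bf III. Proof of Theorem 1}\ec

The proof rests on three lemmas. The first continues $f$ into a family of triangles.
\sp

\noi{\bf Lemma 1}. There are $\rho,\ep>0$ and a function $\mu_\ph(\la)$, continuous on $I\times\{|\la|<\ep\}$ and holomorphic in $\la$, with $\mu_\ph(0)=i\ph$ and the following property. The function $f(\mu_\ph(\la)+\zeta,\la)$, given by (\ref{f}) when $\Re\zeta>\rho/2$, extends to a bounded holomorphic function for $|\la|<\ep$ and $\zeta$ in
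\[\Delta=\{|\Im\zeta|<\Re\zeta<\rho\}.\]

\noi{\bf Proof}. Put
\[L=4(8C_0)^4,\qquad R_h=L^hR_0,\qquad\kappa_h=\kappa R_h^{-1/2},\qquad q(k)=-i(E-\ph)+D\th^2,\]
with $D$ evaluated at $(i\ph,0)$. We choose $\delta_0$ small, $\kappa$ large, $R_0$ large, $\alpha$ small and $\ep$ small, in this order and uniformly in $\ph$. Implied constants may depend on $L,\delta_0,\kappa$ but not on $R_0,\alpha,\ep,h$.

We shall construct holomorphic functions $\mu_h(\la)$, and on the sets
\[T_h=\{|\mu-\mu_h(\la)|<\delta_0R_h^{-2},\ |\la|<\ep\}\]
we shall construct $e_h$, $Q_h=Q+\Sigma_1+\dots+\Sigma_h$ and $V_h$, all holomorphic in $(\mu,\la)$. On part of $T_h$ the free energy will be
\be f_h=e_h+\int\chi_{R_0/2}\log Q_h+\Phi\big([\chi_{R_h}/Q_h],\,V_h\big).\label{fh}\ee

To begin, take $\mu_0=i\ph$ and use (\ref{split}) with $R=R_0$. Let $W$ be the result of integrating with covariance $G_{R_0}$, and set $V_0(\psi)=W(\varrho\psi)$ for a one-component field $\psi$. Set
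\[e_0=\Phi(G_{R_0},V)+{\textstyle\frac12}\int\log P-\int\chi_{R_0/2}\log Q.\]
The singularities of the two integrands cancel, so $e_0$ is holomorphic on $T_0$. As $\la\to0$, $V_0$ tends to zero in each of our norms. For small $\ep$, (\ref{add}) shows that $f_0$ equals (\ref{f}) where $\Re\mu>\delta_0R_0^{-2}/16$.

The induction hypothesis is that $Q_h(k_0)=0$ at $\mu=\mu_h(\la)$, and that
\be R_h^3\,\|V_h\|_{R_h,8\kappa_h}\le\alpha2^{-h},\qquad\|\Sigma_i\|_{R_i}=O(\alpha2^{-i}R_i^{-2})\quad(1\le i\le h).\label{ind}\ee
We also assume that $\Sigma_i$ is even in $\th$, that its bound holds on all of $T_{i-1}$, and that $T_i$ lies in the concentric half of $T_{i-1}$.

By Cauchy's estimate $\partial_\mu\Sigma_i(k_0)=O(\alpha2^{-i})$ on $T_i$. Hence on $T_h$, with $R=R_h$,
\be Q_h(k_0)=(\mu-\mu_h)(1+O(\alpha)).\label{mass}\ee
Apply Proposition 2(a) to each $\Sigma_i$, and Taylor's formula to $Q$. This gives
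\be\big\|\chi_{R/2}\,(Q_h-Q_h(k_0)-q)\big\|_R=O(R_0^{-2}+\alpha+\ep)\,R^{-2}.\label{close}\ee

Consider $C=[(\chi_R-\chi_{LR})/Q_h]$. The function $\tilde\chi=\chi_{R/2}-\chi_{2LR}$ equals 1 on the support of $\chi_R-\chi_{LR}$. Since $\Re D>0$, scaling gives $\|\tilde\chi/q\|_R\le C_LR^2$, with $C_L$ independent of $\delta_0$. We choose $\delta_0$ small compared with $1/C_L$. By (\ref{mass}) and (\ref{close}) the series
\[\frac{\chi_R-\chi_{LR}}{Q_h}=(\chi_R-\chi_{LR})\sum_{n\ge0}(\tilde\chi/q)^{n+1}\big(\chi_{R/2}\,(q-Q_h)\big)^n\]
converges in the Banach algebra. Its support has area $O(R^{-3})$, so
\be\|C\|_R\le C_1R^2,\qquad\int|C|\le C_1R\inv,\label{cov}\ee
where $C_1$ does not depend on $\kappa$. We choose $\kappa^2\ge2C_1$. Then Proposition 1 applies to $C$ and $V_h$, and yields $W$ with
\[R^3\big(|\Phi(C,V_h)|+\|W\|_{R,\kappa_h}\big)\le2\alpha2^{-h}.\]
With $\Sigma$ as in (\ref{abs}), define
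\[e_{h+1}=e_h+\Phi(C,V_h),\qquad\Sigma_{h+1}=\chi_{LR}\,\Sigma,\qquad V_{h+1}(\psi)=(W-W_2)(\Theta_{LR}\psi).\]

The bound on $W_2$ gives the bound on $\Sigma_{h+1}$. By Proposition 2(b),
\[(LR)^3\|V_{h+1}\|_{LR,8\kappa_{h+1}}\le LR^3\sum_{n\ge4}(8C_0L^{-1/2})^n\kappa_h^n\|W_n\|_R
\le\frac{(8C_0)^4}L\,2\alpha2^{-h}=\alpha2^{-h-1}.\]
With our normalization of $r$, the symmetry (\ref{refl}) acts on $\psi$ by $\th\to-\th$ and multiplication by reciprocal constants near $k_0$ and $-k_0$. Every step respects this, so $\Sigma_{h+1}$ is even in $\th$. By Rouch\'e's theorem $Q_{h+1}(k_0)$ has a unique zero $\mu_{h+1}=\mu_h+O(\alpha2^{-h}R^{-2})$ near $\mu_h$, and it is holomorphic in $\la$. For small $\alpha$ this completes the induction.

Now let
\[T_h^+=T_h\cap\{\Re(\mu-\mu_h)>\delta_1R_h^{-2}\},\qquad\delta_1=\delta_0/(10L^2).\]
There $\Re Q_h(k_0)\ge\delta_1R_h^{-2}/2$. Expanding about $q+Q_h(k_0)$ and using (\ref{close}), we see that $[\chi_{R_h}/Q_h]$ itself satisfies (\ref{cov}). (We take $C_1$ large enough for both purposes.) Also $Q_h$ avoids $(-\infty,0]$. Indeed its real part is positive on the support of $\chi_{R_h}$, and on the rest of the support of $\chi_{R_0/2}$ the ratio $Q_h/q$ is close to 1. Thus (\ref{fh}) is holomorphic on $T_h^+$, and bounded uniformly in $h$.

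On $T_h^+\cap T_{h+1}^+$ we have $f_h=f_{h+1}$. This follows from (\ref{add}), (\ref{abs}), and the fact that $\Theta_{LR}=1$ on the support of the new covariance. The rules apply because multiplying $V_h$ by a parameter in the unit disc preserves (\ref{ind}) and changes $Q_{h+1}(k_0)$ only by $O(\alpha R^{-2})$.

Let $\mu_\ph=\lim\mu_h$, so that $\mu_\ph-\mu_h=O(\alpha R_h^{-2})$. Each step depends continuously on $\ph$ and the convergence is uniform, so $\mu_\ph$ is continuous. At $\la=0$ the interaction vanishes and $\mu_\ph=i\ph$. With $\rho=\delta_0R_0^{-2}/4$, the triangle $\mu_\ph+\Delta$ is covered by its subsets
\[\delta_0R_{h+1}^{-2}/8<\Re\zeta<\delta_0R_h^{-2}/4.\]
The $h$th of these lies in $T_h^+$, and only consecutive ones overlap. So the $f_h$ fit together to give the continuation.\qed
\sp

\noi{\bf Lemma 2}. Let $\ph\in I$, let $e^{i\ph}$ have even order $\ell\ge6$, and suppose that $y\notin Z_\ph$ at $s=i\ph$. Then the coefficient of $\la^{2\ell-4}$ in $f(i\ph+\zeta,\la)$ has a derivative that is unbounded as $\zeta\downarrow0$.
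\sp

\noi{\bf Proof}. Call a function {\it regular} if all its derivatives in $(\mu,\la)$ at $(i\ph+\zeta,0)$ are bounded as $\zeta\downarrow0$. Write (\ref{f}) as $\sum_{n\ge0}g^nF_n$. For $n\ge1$, $F_n$ is a finite sum over connected graphs with $n$ four-valent vertices. By (\ref{g}), $g=16xy\tau^2\la^2+O(\la^3)$. So it is enough to show that $F_n$ is regular for $n<\ell-2$, and that $F_{\ell-2}$ at $\la=0$ has an unbounded derivative in $\zeta$.

Apply (\ref{split}) to each line, with $R$ fixed and large depending on $\ell$. A line carrying $G_R$ will be regarded as undirected. Its kernel decreases rapidly, as do the derivatives of the kernel in the parameters. The two remaining terms correspond to the two directions of a line with momentum near $k_0$. Their kernel is
\[\int_0^\infty dp\int\chi_R\;r\,r'^T\,e^{iE(t+p)+ij\th-p\gamma(\th)}.\]
We have $\Re\gamma\ge0$ and $|\gamma'|\le1/2$ on the support. Integrate by parts in $E$, and also in $\th$ when $|j|>p$. A derivative of order $n'$ in the parameters is then seen to be
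\be O\big((1+|z|)^{n'}(1+{\rm dist}(z,\KK))^{-N}\big),\qquad\KK=\{|j|\le-t\},\label{cone}\ee
for every $N$, uniformly in $\zeta$. In particular $F_0$ is regular, since its first derivatives involve only finitely many values of the kernel of $G$.

Suppose a graph is strongly connected, when undirected lines may be traversed both ways. Define the {\it defect} of a directed line to be the distance of its displacement from $\KK$, and that of an undirected line to be its length. The difference of any two vertices is within the total defect of both $\KK$ and $-\KK$, because $\KK$ is a convex cone. Since the cone is pointed, the diameter of the graph is at most a constant times the total defect. By (\ref{cone}) the sum over positions converges uniformly, with all derivatives. So the graph is regular.

Any other graph has a strongly connected component that is a source and another that is a sink. All lines joining the source to the rest are directed outward. Their momenta are near $k_0$ and sum to zero, so the graph vanishes unless their number is a positive multiple of $\ell$. The same holds for the sink. A connected subgraph with $\nu$ vertices has at most $2\nu+2$ outgoing lines, with equality only for a tree. Hence $n\ge\ell-2$, which proves the first assertion.

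When $n=\ell-2$ such a graph consists of two trees of undirected lines, joined by $\ell$ directed lines. On the trees $G_R=G$. So up to a regular term and a nonzero constant factor, $F_{\ell-2}$ is
\be\int_{\sum k_i=0}H\,\prod_{i=1}^\ell\frac{\chi_R(k_i)}{Q(k_i)},\label{melon}\ee
where $H$ is the right side of (\ref{H}), now with the $E_i$ and $\zeta$ unconstrained apart from $\sum E_i=\ell\ph$.

Set $\la=0$. The $\ell$ functions $Q(k_i)$ may be used as local coordinates in place of $E_1,\dots,E_{\ell-1},\zeta$. Thus $H=H_0(\th)+\sum Q(k_i)H_i$ with $H_i$ holomorphic. Where all $Q(k_i)$ vanish we have $\zeta=O(|\th|^2)$. So $H_0(\th)=\HH(\th,y+O(|\th|^2))$, with $y$ evaluated at $i\ph$, and its leading term is $H^*(\th,y)$.

In the term with $H_i$ one denominator cancels and the other momenta are independent. That term is a smooth function paired with a distribution whose Fourier coefficients obey (\ref{cone}) in each variable. It is therefore regular.

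In the term with $H_0$ put $\gamma_i=\gamma(\th_i)-i\ph$, which stays in a closed sector inside the right half-plane. The Fourier transform of $\chi(R^2e)/(\gamma_i-ie)$ in $e=E_i-\ph$ is $e^{-\gamma_it}\,1_{t>0}$ plus a remainder. The remainder and its derivatives in $\gamma_i$ are bounded and rapidly decreasing. The $E$-integral in (\ref{melon}) is the integral over $t$ of the product of these transforms. So, again up to regular terms and a nonzero factor, (\ref{melon}) equals
\[\int_{\sum\th_i=0}\frac{H_0(\th)\,\prod\chi(R\th_i)}{\sum\gamma_i}\,d\th,\qquad
\sum\gamma_i=\ell\zeta+D|\th|^2+O(\zeta|\th|^2+|\th|^4).\]
Differentiate $N$ times, with $N$ large, and replace $\th$ by $\zeta^{1/2}\th$. By dominated convergence the result is
\[(-\ell)^NN!\;\zeta^{(\deg H^*+\ell-1)/2-N-1}\left(\int_{\sum\th_i=0}\frac{H^*(\th,y)\,d\th}{(\ell+D|\th|^2)^{N+1}}+o(1)\right).\]
In polar coordinates the integral is a nonzero beta integral times the spherical integral of Proposition 3. It does not vanish, since $y\notin Z_\ph$.\qed
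\sp

\noi{\bf Lemma 3}. Let $\ph$ be as in Lemma 2. The set of $\la$ for which $f(\cdot,\la)$ continues from $\mu_\ph(\la)+\Delta$ to a neighborhood of $\mu_\ph(\la)$ has capacity zero.
\sp

\noi{\bf Proof}. Let $F(\zeta,\la)=f(\mu_\ph(\la)+\zeta,\la)$. By Montel's theorem, the set of $\la$ for which $F(\cdot,\la)$ extends to $|\zeta|<1/N$ with bound $N$ is relatively closed. If the lemma were false, one of these sets would contain a compact set $B$ of positive capacity.

For small $\zeta_0>0$ let $b_n(\la)$ be the Taylor coefficients of $F(\cdot,\la)$ at $\zeta_0$. They are holomorphic in $\la$. By Lemma 1, $|b_n|\le C(2/\zeta_0)^n$ for $|\la|<\ep$, while $|b_n|\le C(2N)^n$ on $B$. The two-constants theorem gives $\vartheta>0$, independent of $n$ and $\zeta_0$, such that
\[|b_n(\la)|\le C\,\big((2/\zeta_0)^{1-\vartheta}(2N)^\vartheta\big)^n\qquad(|\la|\le\ep/2).\]
If $\zeta_0$ is small enough the Taylor series converges uniformly for $|\zeta-\zeta_0|\le2\zeta_0$ and $|\la|\le\ep/2$. Since $\mu_\ph$ is holomorphic, $f$ then extends as a function of two variables to a neighborhood of $(i\ph,0)$. This contradicts Lemma 2.\qed
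\sp

\noi{\bf Proof of Theorem 1}. Take $I=[\delta,\pi-\delta]$. The $\ph$ for which $e^{i\ph}$ has even order at least 6 form a countable dense set. Let $y$ avoid all the corresponding $Z_\ph$, and let $\la$ be small and avoid all the sets in Lemma 3.

If two of the triangles $\mu_\ph(\la)+\Delta$ meet, their intersection is convex and reaches the region where (\ref{f}) holds. So $f$ is single-valued on their union. By Lemma 3 the vertex is singular for a dense set of $\ph$, and such a vertex lies in none of the open triangles. By continuity no vertex does. It follows that
\[|\Re(\mu_\ph-\mu_{\ph'})|\le|\Im(\mu_\ph-\mu_{\ph'})|\qquad(\ph,\ph'\in I).\]
Thus the vertices fill a Lipschitz arc in the boundary of the union, and this arc tends to $iI$ as $\la\to0$. The singular points form a closed dense subset of the arc, so every point is singular. The image of the arc in the $x$-plane is one of the required arcs. The other is obtained from $x\to-x$.\qed

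\bc{\bf IV. Complex temperature and general interactions}\ec

\noi{\bf Proof of Theorem 2}. Now $x=e^{-2\beta J_1}$, $y=e^{-2\beta J_2}$, $\la=J_3$ and $\tau=\beta$. Take $\beta_1$ large, and follow the polygonal path from $\beta_1$ through $\beta_1+i\pi/J_2$ to $\beta_c+i\pi/J_2$. On the first segment $x$ and $y$ are small. On the second, $0<y<1$ and $|x|<(1-y)/(1+y)$ until the endpoint. So for small $J_3$, (\ref{f}) continues $f$ to points as near the endpoint as we wish.

At the endpoint $a=e^{-2\pi iJ_1/J_2}$, which is not real if $2J_1/J_2\notin\mathbb Z$. Replacing $x$ by $-x$ if necessary, we may suppose $a=e^{-i\ph_0}$ with $0<\ph_0<\pi$. The function $s=-\log a$ is a local coordinate, since
\[ds/d\beta=2J_1+4J_2\,y/(1-y^2)>0\]
there. Condition (\ref{hyp}) holds on a small interval $I$ about $\ph_0$.

For given $\ph$ and $y\in Z_\ph$, the number $x$ is determined up to sign. So only countably many ratios $J_1/J_2=\log x/\log y$ can violate the hypothesis of Lemma 2 at some root of unity. For all other ratios the proof of Theorem 1 applies unchanged.\qed
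\sp

The special form of the interaction was needed only in Lemma 2. This gives a further extension.
\sp

\noi{\bf Theorem 3}. Add to the model finitely many translation-invariant finite-range interactions, each invariant under $\sigma\to-\sigma$ and $j\to-j$, and each with its own coupling constant. Theorems 1 and 2 remain true with $K_3$ (or $J_3$) replaced by the vector $\la$ of all the small couplings, the exceptional set now being pluripolar. In particular they hold for almost every small real $\la$.
\sp

\noi{\bf Proof}. For a nearest-neighbor bond $e$ let $n_e=1$ if its spins agree, and $n_e=0$ otherwise. An even product of spins is a polynomial in these. So, apart from a constant, the added interaction can be written as a reflection-symmetric sum $\sum_A\la_An_A$ over sets of bounded diameter, where $n_A=\prod_{e\in A}n_e$.

Expand $\prod_A(1+(e^{\la_A}-1)n_A)$ and group the sets into overlapping clusters. We get the sum of $\prod_iw(B_i)\,n_{B_i}$ over families of disjoint sets $B_i$. Here $w(B)$ is the sum of $\prod(e^{\la_A}-1)$ over the clusters with union $B$. For each $C$ we have $\sum_{B\ni e}C^{|B|}|w(B)|\to0$ as $\la\to0$.

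In the Grassmann integral an edge is free of contour lines exactly when its term $-\xb X\xi$ or $-\eb Y\eta$ in (\ref{S}) is used. So we may replace each $n_e$ by that term. These terms commute and have square zero, so the sum over disjoint families becomes $\exp\sum_Bw(B)\,n_B$. We have therefore added to $V$ an interaction that is holomorphic, invariant under (\ref{refl}), and tends to zero with $\la$ in each norm. Lemma 1 uses nothing more.

Lemma 2 applies on the axis where the added couplings vanish. In Lemma 3 we use the two-constants theorem for a nonpluripolar compact subset of a ball \cite{klimek}. The rest of the proof is unchanged.\qed

\bc{\bf Appendix A. Proofs of Propositions 1 and 2}\ec

We use the standard bound on fermionic cumulants; see \cite{gm}, and \cite{ggm} for the Pfaffian form. Suppose the entries of $C$ are inner products of vectors of norm at most $\kappa$. Then the joint cumulant of $p$ monomials of total degree $n$ is at most
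\[\kappa^{n-2(p-1)}\sum_T\prod_{l\in T}|C(l)|\]
in absolute value. Here $T$ runs over the sets of $p-1$ disjoint pairs of fields that connect the monomials into a tree. The hypothesis holds, with vectors in $L^2$ of the torus, when $\int|C|\le\kappa^2$. It also holds for a finite matrix of operator norm at most $\kappa^2$.

Consider the term of order $p\ge2$ in $\Phi+W$, with vertices of degrees $n_1,\dots,n_p$. It carries a factor $1/p!$. There are at most $\prod2^{n_i}$ choices of external fields. By Cayley's formula there are at most $(p-2)!\prod n_i2^{n_i-1}\le(p-2)!\prod4^{n_i}$ trees. The weight of the external points is at most the product of the weights of the vertices and of the tree lines. Summing over positions along the tree, we bound the term by
\[(\|C\|_R/\kappa^2)^{p-1}\,\|V\|_{R,8\kappa}^p.\]
This also holds for $p=1$, and summing over $p$ gives Proposition 1.\qed
\sp

For Proposition 2, the kernel of $\chi_{R'/2}$ is $e^{i\ph t}\phi(z)$, where $\phi(z)=R'^{-3}\phi_0(t/R'^2,j/R')$ and $\phi_0$ is a fixed Schwartz function. Let $\phi_z$ be the translate of $\phi$ by $z$, and let $\bar z=(t,-j)$. If $|z|_{R'}\le1$, Taylor's formula gives, in the weighted $\ell^1$ norm at scale $R'$,
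\[\|\phi_z-\phi\|=O(|z|_{R'}),\qquad\|\phi_z+\phi_{\bar z}-2\phi\|=O((|t|+j^2)/R'^2).\]
If $|z|_{R'}>1$ both are $O(|z|_{R'}^2)$. Since $|z|_{R'}\le(R/R')|z|_R$, the second is always $O((R/R')^2(1+|z|_R)^2)$. This gives (a).

For (b), consider a monomial $\psi_{z_1}\cdots\psi_{z_n}$ with diameter $d$ at scale $R'$. We claim that the substitution turns it into a polynomial of weighted norm at most $C_0^nd^2$. This is immediate when $d>1$. When $d\le1$, each $(\Theta_{R'}\psi)_{z_i}$ is a combination, with unimodular coefficients, of the two linear forms $(\chi_{R'/2}(\pm k)\psi)_{z_1}$, plus a remainder of norm $O(d)$. Each form has square zero. So every nonzero term in the product contains at least $n-2\ge2$ remainders, and the claim follows. Now use ${\rm diam}_{R'}\le(R/R')\,{\rm diam}_R$.\qed

\bc{\bf Appendix B. The tree amplitude}\ec

We prove Proposition 3. Throughout, $c^2=uv$, and momenta are written multiplicatively as points $k=(X,Y)$. Let $\mathcal A$ be the first factor in (\ref{H}).
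\sp

\noi{\it One vertex.} Let $v\ne0$ be small and let $u$ be near $e^{-i\ph}$. By (\ref{P}), the completed curve $\CC$ defined by $P=0$ is a double cover of the $X$-line, branched at the four distinct points $a^{\pm1},b^{\pm1}$. It is smooth of genus one, and $M$ has a one-dimensional null space at its finite points. We claim:
\begin{quote}If $k_1,\dots,k_4\in\CC$ are distinct, their product is 1, and no two have product 1, then their null vectors are linearly independent.\end{quote}

By the first two equations in (\ref{null}), the null vector is a fixed invertible linear image of $(\xi,X\xi,\xb,X\inv\xb)$. This is proportional to $(1,X,Xh,h)$, where $h=\xb/(X\xi)$. Eliminating $\eta,\eb$ and then using $P=0$, we find
\[h=\frac{1+v^2-v(Y+Y\inv)-u(1-v^2)X\inv}{uv\,(Y-Y\inv)},\qquad
h^2=\frac{(X-a)(X-b)}{(1-aX)(1-bX)}.\]
So the zeros of $h$ are the branch points $p_a,p_b$, while a fiber of $X$ is linearly equivalent to $2p_a$. If the null vectors were dependent, a nonzero combination of $1,X,Xh,h$ would vanish at the $k_i$. The divisor $\sum(k_i)$ would then be equivalent to $3p_a+p_b$.

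On the other hand, consider the function $P(k_1k_2/k)$ on $\CC$. It is not a multiple of $P(k)$, because $k_1k_2\ne1$ and the constant term $(1+u^2)(1+v^2)$ of $P$ is nonzero. It has at most simple poles at the four points where $X=0$ or $\infty$. It vanishes at the distinct points $k_1,k_2,k_3\inv,k_4\inv$, whose sum is therefore equivalent to $4p_a$. The involution $k\to k\inv$ has no fixed points on $\CC$, so it is translation by a point of order two. Hence $\sum(k_i)$ is also equivalent to $4p_a$. This makes $p_a$ equivalent to $p_b$, which is impossible in genus one. The claim is proved.
\sp

\noi{\it Nonvanishing.} Put $\omega=e^{i\ph}$ and $\ell=2m+2$. Consider the connected region where $\prod Y_i=1$ and all $vY_i^{\pm1}$ are small. There $P(X_i,Y_i)=0$ has a root $X_i$ near $1/u$, and $\prod X_i=1$ determines $u$ near $1/\omega$. So $\mathcal A$ continues meromorphically to this region. We shall find a nonzero multiple residue.

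Put $v=t^3$ and
\[Y_i=y_i/t\quad(i\le3),\qquad Y_i=y_i\quad(4\le i\le\ell-3),\qquad Y_i=ty_i\quad(i\ge\ell-2).\]
An internal line of a tree splits the legs into a set $S$ and its complement, with $|S|=2n+1$ and $1\le n\le m-1$. Its denominator $P_S=P(\prod_Sk_i)$ is holomorphic at $t=0$. Its value there is a nonzero constant, unless one of the two sets contains the first three legs and the other contains the last three. If $S$ contains the first three and none of the last three, then at $t=0$
\[P_S=(1-\omega^{-2})\Big(w_n-\prod_Sy_i\Big),\qquad w_n=-2i\,\frac{\sin n\ph\,\sin(n+1)\ph}{\sin\ph}\ne0.\]

Let $S_n=\{1,\dots,2n+1\}$. At $t=0$ the equations $P_{S_n}=0$ for $1\le n\le m-1$ read
\[y_1y_2y_3=w_1,\qquad y_{2n+2}\,y_{2n+3}=\rho_n=\frac{\sin(n+2)\ph}{\sin n\ph}\quad(1\le n\le m-2).\]
At a generic solution no other $P_S$ vanishes. This is clear if $S$ splits one of the pairs $\{2n+2,2n+3\}$. Otherwise its vanishing would mean that a product of $n-1$ of the $\rho_i$, with distinct indices other than $1,\dots,n-1$, equals $\rho_1\cdots\rho_{n-1}$. This is a relation in $\mathbb Q(\omega)$, so by Galois conjugation we may take $\ph=\pi/(m+1)$. But then the numbers $\rho_n=\cos2\ph+\sin2\ph\,\cot n\ph$ are positive and strictly decreasing, and there is no such relation.

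The $P_{S_n}$ have independent differentials in the $y_i$. So for small $t>0$ there is a point at which they vanish, the denominators of all other splittings do not, and the $k_i$ are distinct. Evaluate $\mathcal A\prod_nP_{S_n}$ there. A tree is determined by its $m-1$ splittings, so only the chain with splittings $S_1,\dots,S_{m-1}$ survives.

On $\CC$ the matrix $PG$ is the tensor product of nonzero null vectors at $k$ and $k\inv$. So the value is a nonzero multiple of a product of $m$ determinants of null vectors, one for each vertex. At every vertex the four momenta have product 1. They are distinct and no two have product 1: two legs have $X_iX_j$ near $\omega^2\ne1$, and the other cases are settled by the powers of $t$ in $Y$. By the claim no determinant vanishes. Therefore $\mathcal A\not\equiv0$.
\sp

\noi{\it Positivity.} Let $v\in\VV$ be positive imaginary, and let $\th$ be real and small. If $s$ is imaginary then $|u|=|a|=|b|=1$, and $\gamma(\th_i)$ is imaginary by (\ref{P}). So the solution $s$ of $\sum\gamma(\th_i)=i\ell\ph$ is imaginary, and all the momenta in (\ref{H}) lie on the real torus. With $\varkappa=c/\sqrt{2u}$, so that $\varkappa^2=v/2$, set
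\[\xi'=\sqrt{2u}\,\xi+\varkappa(\eta+\eb),\qquad\xb'=\sqrt{2u}\,\xb-\varkappa(\eta-\eb).\]
Complete the square in $\xi,\xb$ in (\ref{S}), and use $2u/(X-u)=(X+u)/(X-u)-1$. This shows that the covariance of $(\xi',\xb',\eta,\eb)$ differs by a matrix independent of $k$ from the covariance of
\[S'=\sum_z\Big[-\xb'\,\frac{X-u}{X+u}\,\xi'-\eb Y\eta+\varkappa\,\xb'(\eta+\eb)+\varkappa\,\xi'(\eta-\eb)\Big].\]
A constant matrix contributes nothing to the sum of trees. Indeed, contracting two vertices with it gives a form of degree six in the four variables at one site, and this is zero. So $A$ may be computed from $S'$, up to a nonzero factor.

On the real torus $(X-u)/(X+u)$ is imaginary, and $i\bar\varkappa=\varkappa$. Therefore $S'$ is unchanged if we conjugate its coefficients and then substitute
\[(\xi',\xb',\eta,\eb)\to(\xb',\xi',i\eta,-i\eb).\]
This operation multiplies the vertex by a constant, and takes a null vector at $k$ to a null vector at $k\inv$. It follows that the second factor in (\ref{H}) is $\bar{\mathcal A}$ times a continuous nonvanishing function of $\th$. Thus $\HH$ is $|\mathcal A|^2$ times such a function.

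Since $\mathcal A\not\equiv0$ we conclude that $\HH\not\equiv0$. Moreover, for imaginary $v$ the polynomial $H^*(\cdot,v)$ has constant argument on the real hyperplane wherever it is nonzero. Its spherical integral therefore does not vanish unless $H^*(\cdot,v)\equiv0$, and this happens for only countably many $v$. So the integral is a holomorphic function on $\VV$ that is not identically zero, and its zeros are countable.\qed

\end{document}
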